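\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theirtheorem}{Theorem}
\renewcommand{\thetheirtheorem}{\Alph{theirtheorem}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Fc}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\w}{\mathsf w}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bdot}{\boldsymbol{\cdot}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{The Coset Condition and Additive Bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

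\begin{abstract}
Let $S$ be a sequence over a finite abelian group $G$ whose subsequence sums do not cover $G$, and let $H$ be their stabilizer. By Kneser's Theorem, at most $|G/H|-2$ terms lie outside $H$, and Olson's coset condition rests on this bound. We prove a logarithmic replacement. If a term of order $n\geq 2$ modulo $H$ is given the weight $\log(1+cn)/n$, with $c>0$ an absolute constant, then the total weight is less than $\log|G/H|$. The statement is false for $c>1/\sqrt2$, so both the main term and the order of the second term of the weight are best possible. We deduce versions of the theorems of Olson, Gao and Grynkiewicz under an asymptotically optimal coset condition.

We then consider the strong Additive Basis Conjecture for an arbitrary modulus $m$. Any $m+O(m/\log m)$ generating sets of a group of exponent $m$ form an additive basis. On the other hand, the exact form of the conjecture does not extend to composite moduli: for infinitely many $m$, even $m+\lfloor\sqrt m/12\rfloor$ bases of $C_m^r$ need not suffice. We also bound the weight of a zero-sum free sequence by $\log|G|$, which gives $\mathsf D(C_m^r)=r(m+O(m/\log m))$ uniformly in $r$.
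\end{abstract}

\maketitle

\section{Notation and Overview}

\subsection{Notation}
Throughout, $G$ is a finite abelian group, $\exp(G)$ is its exponent, $C_m=\Z/m\Z$, and logarithms are natural. We write $H<G$ for a proper subgroup and $\phi_H:G\to G/H$ for the quotient map. A set $A\subseteq G$ has \emph{stabilizer} $\mathsf H(A)=\{x:\;x+A=A\}$ and is \emph{aperiodic} if this group is trivial. We put $\la A\ra_*=\la A-A\ra$, and $nA$ is the $n$-fold sumset.

Our conventions for sequences are those of \cite{GHK,Gry}. Thus $\Fc(G)$ consists of the finite unordered sequences $S=g_1\bdot\ldots\bdot g_N$ over $G$, and $g^{[k]}$ stands for $k$ copies of $g$. The length, sum, support and maximum multiplicity of $S$ are $|S|$, $\sigma(S)$, $\supp(S)$ and $\mathsf h(S)$. If $T$ is a subsequence, we write $T\mid S$, and $S\bdot T^{[-1]}$ is its complement. We abbreviate $\la S\ra=\la\supp(S)\ra$ and set
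$$\Sigma_n(S)=\{\sigma(T):\;T\mid S,\ |T|=n\},\qquad \Sigma(S)=\{\sigma(T):\;T\mid S\}.$$
Note that $\Sigma(S)$ includes the empty sum. The sequence $S$ is \emph{zero-sum free} if no nonempty subsequence has sum zero. The \emph{Davenport constant} $\mathsf D(G)$ is one more than the maximal length of such a sequence.

Fix $c=e^{-157}$; we make no attempt to optimize this value. Define
$$\w(n)=\frac{\log(1+cn)}{n}\qquad\mbox{and}\qquad \w(S)=\sum_{j:\;g_j\neq 0}\w(\ord(g_j)).$$
The function $\w(n)$ is decreasing, and $\w(n)=(\log n-O(1))/n$.

\subsection{Overview}
The subsums of a long sequence can miss part of $G$ because nearly all its terms lie in one coset. Olson \cite{Olson} proved that nothing else can go wrong when $|S|\geq 2|G|-1$, and Gao \cite{Gao} shortened the required length.

\begin{theirtheorem}[Olson, Gao]\label{thm-olson}
Let $S\in\Fc(G)$ with $|S|\geq |G|+\mathsf D(G)-1$. If each coset of each subgroup $H<G$ misses at least $|G/H|-1$ terms of $S$, then $\Sigma_{|G|}(S)=G$.
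\end{theirtheorem}

Grynkiewicz \cite{Gry} lists three directions in which this might be improved: shortening $S$, replacing $|G|$-term subsums by $n$-term subsums, and lowering the number $|G/H|-1$ in the \emph{coset condition}. He obtains optimal results in the first two directions. This paper concerns the third.

The number $|G/H|-1$ comes from Kneser's Theorem. If $H=\mathsf H(\Sigma(S))<G$ and $e$ terms lie outside $H$, then $e+1\leq|\phi_H(\Sigma(S))|\leq |G/H|-1$. This is sharp for cyclic quotients. For a quotient $C_m^r$, however, the natural examples have only about $rm$ terms outside $H$. Our main result closes this gap.

\begin{theorem}\label{thm-main}
Let $S\in\Fc(G)$ and $H=\mathsf H(\Sigma(S))$. If $\Sigma(S)\neq G$, then
$$\w(\phi_H(S))<\log|G/H|.$$
\end{theorem}

For a nontrivial finite abelian group $Q$, let
$$\mathsf f(Q)=\min\Big\{|Q|-1,\ \frac{\exp(Q)\log|Q|}{\log(1+c\exp(Q))}\Big\}.$$
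In particular, $\mathsf f(C_m^r)\leq r(m+O(m/\log m))$. Items 1 and 2 below strengthen Theorem \ref{thm-olson} and \cite[Theorem 1.3.1]{Gry}, respectively.

\begin{theorem}\label{thm-coset}
Let $S\in\Fc(G)$. Suppose each coset of each subgroup $H<G$ misses at least $\mathsf f(G/H)$ terms of $S$.
\begin{itemize}
\item[1.] If $|S|\geq |G|+\mathsf D(G)-1$, then $\Sigma_{|G|}(S)=G$.
\item[2.] If $n\geq\exp(G)$, $\mathsf h(S)\leq n$ and $|S|\geq |G|+n-1$, then $\Sigma_n(S)=G$.
\end{itemize}
\end{theorem}

\subsection*{Example A.1}
Let $e_1,\ldots,e_r$ be a basis of $G=C_m^r$, where $m\geq 3$, and let $S=0^{[\ell]}\bdot e_1^{[m-2]}\bdot\ldots\bdot e_r^{[m-2]}$ with $\ell$ large. Then $-e_1\notin\Sigma(S)$. If $G/H$ has rank $d$, then each $H$-coset misses at least $d(m-2)$ terms, while $\mathsf f(G/H)\leq d\log m/\w(m)$. Letting $m\to\infty$, we see that $\mathsf f$ cannot be replaced by $(1-\varepsilon)\mathsf f$ in Theorem \ref{thm-coset}.1 for any $\varepsilon>0$.

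\subsection*{Example A.2}
Let $m\geq 4$ be even, let $G=C_m^2/\la(\frac m2,\frac m2)\ra$, and let $S$ consist of $m-2$ copies each of the classes of $(1,0)$ and $(0,1)$. All terms have order $m$. The only class missing from $\Sigma(S)$ is that of $(-1,\frac m2-1)$, so $\Sigma(S)$ is aperiodic. As $m\to\infty$,
$$\w(S)-\log|G|\longrightarrow\log(2c^2).$$
Hence Theorem \ref{thm-main} fails for every $c>1/\sqrt2$. In particular, the weight cannot be improved to $(\log n-o(1))/n$.

\medskip

The third direction contains a well-known problem. Jaeger, Linial, Payan and Tarsi \cite{JLPT} conjectured that, for $p$ prime, the union with repetition of $O_p(1)$ bases of $C_p^r$ is an \emph{additive basis}, that is, a sequence $S$ with $\Sigma(S)=C_p^r$. The strong form of the conjecture asks for $p$ bases; see also \cite{ALM}. Keevash \cite{Keevash} recently proved that $2p-2$ bases suffice, and he reports a similar proof by Zhou. For a general group of exponent $m$, Lev, Muzychuk and Pinchasi \cite{LMP} showed that more than $2m\log\log_2|G|$ generating sets suffice.

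Let $\mathsf b(m)$ be the least $k$ such that, in every finite abelian group of exponent dividing $m$, the union with repetition of any $k$ generating sets is an additive basis. The analogue of the strong conjecture would be $\mathsf b(m)\leq m$. We show that this is true asymptotically, but that it can fail by a power of $m$.

\begin{theorem}\label{thm-bases}
Let $m\geq 2$.
\begin{itemize}
\item[1.] We have $\mathsf b(m)\leq\big\lceil\frac{m\log m}{\log(1+cm)}\big\rceil=m+O(m/\log m)$.
\item[2.] Suppose $m=PQ$ with $\gcd(P,Q)=1$ and $15\leq P<Q$, and let $u=\lfloor(2P-8)/21\rfloor$. For some $r$, there are $m-1+u$ bases of $C_m^r$ whose union is not an additive basis. Thus $\mathsf b(m)\geq m+u>m$.
\end{itemize}
\end{theorem}

Taking $Q=P+1$ gives $\mathsf b(m)\geq m+\sqrt m/11$ for infinitely many $m$. We do not know the maximal order of $\mathsf b(m)-m$, and we do not settle whether $\mathsf b(p)\leq p$ for primes.

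The same weight controls zero-sum free sequences.

\begin{theorem}\label{thm-davenport}
If $S\in\Fc(G)$ is zero-sum free, then $\w(S)\leq\log|G|$. Consequently, if $\exp(G)=m\geq 2$, then
$$\mathsf D(G)\leq 1+\frac{m\log|G|}{\log(1+cm)}.$$
In particular, $\mathsf D(C_m^r)=r(m+O(m/\log m))$ with an absolute implied constant.
\end{theorem}

The classical estimate is $\mathsf D(G)\leq m(1+\log(|G|/m))$ \cite{vEBK}, and Wang \cite{Wang} recently obtained $\mathsf D(G)\leq\frac{16}{5}rm$ for groups of rank $r$. Girard \cite{Girard} proved $\mathsf D(C_m^r)\sim rm$ for fixed $r$. Gao, Geroldinger, Wang and Zeng \cite{GGWZ} showed that $\mathsf D(C_m^r)=r(m-1)+1$ when $m$ is large in terms of $r$, but not when $m$ has two prime divisors and $r$ is large in terms of $m$.

To prove Theorem \ref{thm-main}, we view the dual group of $G$ as a finite subset of $(\C^\times)^{|S|}$. Then $\Sigma(S)=G$ says that multilinear polynomials interpolate arbitrary values on this set. We construct such polynomials by an $L^2$ estimate, using a weight with isolated singularities. This is the strategy long used for Fujita's freeness conjecture \cite{AS}, a proof of which has been announced in \cite{OpenAI}. The weight is found by minimizing a function of valuations, a finite analogue of the $H$-invariant in K-stability \cite{HanLi}. We claim no novelty for these general ideas, and we use no results from those three papers. The work specific to our problem is to average over random boxes of monomials, to estimate their orders of vanishing with the sharp constant, and to exploit the matroid that results.

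Section \ref{sec-tools} collects the tools. Section \ref{sec-obstruction} attaches a matroid to every sequence with $\Sigma(S)\neq \la S\ra$. Section \ref{sec-subsums} contains the proofs of the four theorems.

\section{Valuations and Matroids}\label{sec-tools}

Let $\T=(\C^\times)^N$ and $R=\C[z_1^{\pm1},\ldots,z_N^{\pm1}]$. Let $\mu:Y\to\T$ be projective and birational with $Y$ smooth. Regular parameters $y_1,\ldots,y_k$ at a scheme point of $Y$, together with weights $\xi_1,\ldots,\xi_k\geq0$, define a \emph{monomial valuation} $v_\xi$. Its value on $f$ is the least $\xi\cdot\alpha$ such that $y^\alpha$ occurs in the expansion of $f$. By a \emph{valuation} we always mean one obtained in this way, the trivial one included. Its \emph{center} is the irreducible subvariety of $\T$ defined by the ideal $\{f\in R:\;v(f)>0\}$.

We need the following standard properties of the \emph{log discrepancy} $A(v)$; see \cite[Sections 3--5]{JM}.

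\begin{theirtheorem}\label{thm-JM}
The function $A$ is invariant under automorphisms of $\T$, is positive on nontrivial valuations, and satisfies the following.
\begin{itemize}
\item[1.] If $K_{Y/\T}=\sum_i(a_i-1)\{y_i=0\}$ near the given point, then $A(v_\xi)=\sum_i a_i\xi_i$.
\item[2.] Let $E=\sum_iE_i$ be a simple normal crossing divisor on $Y$ containing the exceptional locus, and let $v$ be a valuation. There is a valuation $v'$, monomial at the generic point of a stratum of $E$ with weights $v(E_i)$, such that $A(v')\leq A(v)$, the center of $v'$ contains that of $v$, and $v'(f)=v(f)$ whenever the divisor of $f$ on $Y$ is supported on $E$.
\end{itemize}
\end{theirtheorem}

We also use H\"ormander's estimate in the following form \cite[Chapter 5]{Demailly}. Integrals are taken with respect to Lebesgue measure.

\begin{theirtheorem}\label{thm-L2}
Let $\Omega\subseteq\C^d$ be a pseudoconvex domain. Let $\psi$ be the sum of a plurisubharmonic function and a smooth strictly plurisubharmonic function on $\Omega$. Let $\chi$ be smooth and compactly supported, with $e^{-\psi}$ integrable on the support of $\bar\partial\chi$. Then there is a function $h$ with $\bar\partial h=\bar\partial\chi$ and $\int_\Omega|h|^2e^{-\psi}<\infty$.
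\end{theirtheorem}

For a finite set $X\subseteq\Z^N$, let $V_X\subseteq R$ be the span of the monomials $z^a$ with $a\in X$. For a valuation $v$, let $\rho_\tau(X)$ be the dimension of the image of $V_X$ in $R/\{f:\;v(f)\geq\tau\}$, and put
$$\Theta(X,v)=\int_0^\infty e^{-\tau}\rho_\tau(X)\,d\tau.$$
Any basis $(f_i)$ of $V_X$ has at least $\rho_\tau(X)$ members with $v(f_i)<\tau$. Therefore
\begin{equation}\label{eq-basis}
\Theta(X,v)\leq\sum_ie^{-v(f_i)}.
\end{equation}
Equality holds if the basis is \emph{adapted} to $v$, meaning that each subspace $\{f\in V_X:\;v(f)\geq\tau\}$ is spanned by basis elements. Adapted bases always exist.

\begin{lemma}\label{lem-box}
Let $m\Z^N\subseteq\Lambda\subseteq\Z^N$ be a lattice. For a vector $\ell$ of positive multiples of $m$, let $X(\ell)=\Lambda\cap\prod_j[0,\ell_j)$. Let $k_1,\ldots,k_N\geq 0$, and suppose $X'\subseteq\Z^N\cap\prod_j[0,\ell_j+k_j)$ meets at most $q$ cosets of $\Lambda$. Then
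$$\Theta(X',v)\leq q\,\Theta(X(\ell),v)\prod_{j=1}^N\Big(1+\frac{k_j+2m}{\ell_j}\Big).$$
\end{lemma}

\begin{proof}
Each $\rho_\tau$ is the rank function of a family of vectors. It is invariant under translation because monomials are units of $R$. Hence $\Theta(\cdot,v)$ is monotone, submodular and translation invariant, and it vanishes on the empty set.

The set $X(\ell)$ is a union of $\ell_j/m$ consecutive translates of one slab. By submodularity, the increase in $\Theta$ on adding a further slab is at most the preceding increase. Thus $\Theta(X(\ell),v)/\ell_j$ is nonincreasing in $\ell_j$, for each $j$.

Every coset of $\Lambda$ has a representative in $(-m,0]^N$. So the part of $X'$ in one coset can be translated into some $X(\ell')$ with $\ell_j\leq \ell_j'\leq\ell_j+k_j+2m$. Summing over the cosets gives the result.
\end{proof}

\begin{lemma}\label{lem-orthant}
Let $\kappa>0$, and let $\lambda_j,s_j>0$ for $j$ in a finite set $I$. Put
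$$\sigma_j=\Big\lceil\kappa\Big(\frac{e^{\lambda_js_j}-1}{\lambda_j}-s_j\Big)\Big\rceil,\qquad\theta_j=\frac{\lambda_j/\kappa}{1-e^{-\lambda_j/\kappa}},\qquad U=\prod_{j\in I}\{0,\ldots,\sigma_j\}.$$
Then every finite $W\subseteq\Z_{\geq0}^I$ satisfies
$$\sum_{\gamma\in W}e^{-\lambda\cdot\gamma/\kappa}\leq|W+U|\prod_{j\in I}\theta_je^{-\lambda_js_j}.$$
\end{lemma}

\begin{proof}
First let $|I|=1$ and $|W|=k\geq1$. The left side is at most $\theta\kappa(1-e^{-\lambda k/\kappa})/\lambda$. Bounding the concave function $(1-e^{-\lambda x})/\lambda$ by its tangent at $x=s$, we find that this is at most $\theta e^{-\lambda s}(k+\sigma)$. Since $|W+U|\geq k+\sigma$, the claim follows. Applying it to level sets gives
$$\sum_{i\geq 0}f(i)e^{-\lambda i/\kappa}\leq\theta e^{-\lambda s}\sum_{i}\max_{0\leq h\leq\sigma}f(i-h)$$
for every $f\geq0$ with finite support in $\Z_{\geq 0}$.

In general, slice $W$ into sets $W_i$ according to the last coordinate, and write $U=U'\times\{0,\ldots,\sigma\}$. Apply induction to each slice, and then apply the last inequality to $f(i)=|W_i+U'|$. The $i$-th slice of $W+U$ has at least $\max_hf(i-h)$ elements, which completes the proof.
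\end{proof}

The next lemma adapts the Poisson clock argument of \cite{CCPV}. For a vector $x$ indexed by a set containing $F$, we write $x(F)=\sum_{j\in F}x_j$.

\begin{lemma}\label{lem-matroid}
Let $\M$ be a matroid on $J$, and let $x\in\R_{>0}^J$ satisfy $x(F)\leq\rk(F)$ for all $F\subseteq J$. Let $Y_j\geq0$ be independent bounded random variables, and define $Y_j^*$ by $\Pb(Y_j^*\leq y)=\Pb(Y_j\leq y)^{1/x_j}$. Then
$$\E\max_{I\text{ a base}}\sum_{j\in I}Y_j\geq\sum_{j\in J}x_j\,\E Y_j^*.$$
\end{lemma}

\begin{proof}
By the greedy algorithm, the maximum equals $\int_0^\infty\rk\{j:\;Y_j>y\}\,dy$. Fix $y$ and write $\Pb(Y_j\leq y)=e^{-x_jT_j}$. It suffices to show
$$\E\rk\{j:\;Y_j>y\}\geq\sum_jx_j(1-e^{-T_j}),$$
and by continuity we may take all $T_j$ finite.

Run independent Poisson processes of rate $x_j$ on the real intervals $[0,T_j]$. Let $J_t$ be the set of $j$ whose process has a point in $[t,\infty)$, and let $h(t)=\E\rk(J_t)$. Then $J_0$ has the distribution of $\{j:\;Y_j>y\}$. The span of $J_t$ has $x$-weight at most $\rk(J_t)$. So, for $t$ different from the $T_j$,
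$$-h'(t)=\E\sum_{T_j>t,\ j\notin\operatorname{span}(J_t)}x_j\geq\sum_{T_j>t}x_j-h(t).$$
Now multiply by $e^{-t}$ and integrate over $t\geq0$.
\end{proof}

\section{The Matroid of an Incomplete Sequence}\label{sec-obstruction}

For $y\geq0$, let
$$\Psi(y)=-\log\int_0^1e^{-yt}\,dt=\log\frac{y}{1-e^{-y}}.$$
This function is increasing and concave, with $\Psi(0)=0$. It satisfies
\begin{equation}\label{eq-psi}
\Psi(y)\geq\log y\qquad\mbox{and}\qquad\Psi(y)\geq y/2-y^2/24,
\end{equation}
the latter because $\sinh(x)/x\leq e^{x^2/6}$. For a matroid on $J$ and $\lambda\in\R_{>0}^J$, let $\B_\lambda$ be the set of bases $I$ that maximize $\lambda(I)$.

\begin{proposition}\label{prop-matroid}
Let $S=g_1\bdot\ldots\bdot g_N$ satisfy $\la S\ra=G\neq\Sigma(S)$, and let $n_j=\ord(g_j)$. Let $0\leq b_j<1$, and let $s=(s_1,\ldots,s_N)$ be a bounded random vector such that $s_j\geq1$ and
\begin{equation}\label{eq-budget}
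n_jb_j+\E s_j<3\quad\mbox{ for all $j$}.
\end{equation}
Then there is a loopless matroid $\M$ on a nonempty set $J\subseteq\{1,\ldots,N\}$ such that, with $K=\la g_j:\;j\notin J\ra$, every $\lambda\in\R_{>0}^J$ satisfies
\begin{equation}\label{eq-main}
\E\max_{I\in\B_\lambda}\sum_{j\in I}\big(\Psi(\lambda_js_j)-\lambda_j\big)+\sum_{j\in J}\lambda_jb_j\leq\log|G/K|.
\end{equation}
\end{proposition}

\begin{proof}
Rounding the $s_j$ up slightly, we may assume that $s$ takes finitely many values, all rational and each with positive probability. Let $m=\exp(G)$, and let $\Lambda$ be the kernel of $\pi:\Z^N\to G$, $\pi(a)=\sum_ja_jg_j$. Embed the dual group of $G$ as
$$\Gamma=\{(\chi(g_1),\ldots,\chi(g_N)):\;\chi\in\widehat G\}\leq\T.$$
Let $\kappa$ be a positive integer such that all values of all $\kappa s_j$ are multiples of $m$. Put $X_s=X(\kappa s)$, as in Lemma \ref{lem-box}, and $V_s=V_{X_s}$. Each space $V_s$ contains $1$ and consists of $\Gamma$-invariant functions. Define
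$$A_b(v)=A(v)-\sum_{j=1}^Nb_j\,v(z_j^{n_j}-1),\qquad F(v)=\kappa A_b(v)+\E\log\Theta(X_s,v).$$
Theorem \ref{thm-JM} with $Y=\T$ gives $\sum_jv(z_j^{n_j}-1)\leq A(v)$. Hence $A_b(v)>0$ for nontrivial $v$.

\subsection*{Step A} $F$ attains its minimum.

Given a tuple $f$ of bases $(f_{s,i})_i$ of the spaces $V_s$, let
$$F_f(v)=\kappa A_b(v)+\E\log\sum_ie^{-v(f_{s,i})}.$$
By \eqref{eq-basis}, we have $F(v)=\min_fF_f(v)$. Choose a log resolution $(Y,E)$ of the product of all $f_{s,i}$ and all $z_j^{n_j}-1$. By Theorem \ref{thm-JM}, it suffices to minimize $F_f$ over the valuations $v_\xi$ attached to the strata of $E$. Their weight vectors form finitely many closed cones. On each cone $F_f$ is continuous, and it tends to infinity with $\xi$, since $1\in V_s$ makes the logarithms nonnegative. So $F_f$ attains its minimum.

This minimum depends only on the following data: the coefficients of $K_{Y/\T}$, the orders of the chosen functions along the components of $E$, and the list of sets of components with nonempty intersection. Finitely many such data suffice as $f$ varies. Indeed, given a smooth irreducible locally closed family $\mathfrak B$ of tuples, resolve the corresponding functions on $\T\times\mathfrak B$. By generic smoothness, the fibers over a dense open subset of $\mathfrak B$ are log resolutions with constant data, and Noetherian induction deals with the remaining tuples. Thus $\min F_f$ takes only finitely many values, and the least of them is $\min F$.

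\subsection*{Step B} Some minimizer of $F$ has a center of positive dimension.

Assume instead that every minimizer is centered at a point. Fix a minimizer $v$ and bases $f$ adapted to it. Put $\tau_{s,i}=v(f_{s,i})$ and $\tau_s=\max_i\tau_{s,i}$, and define
$$D(v')=A_b(v')-A_b(v)+\frac1\kappa\,\E\max_i\big(\tau_{s,i}-v'(f_{s,i})\big).$$
Then $\kappa D(v')\geq F_f(v')-F(v)\geq F(v')-F(v)\geq0$. Also $D(v)=0$, and every zero of $D$ minimizes $F$.

Let $\Omega=\T\times\{\zeta\in\C:\;|\zeta|<1\}$. For a small $\eta>0$, the function
\begin{align*}
\varphi(z,\zeta)={}&\sum_jb_j\log|z_j^{n_j}-1|+\frac1\kappa\,\E\log\max_i\Big(|f_{s,i}(z)|\,|\zeta|^{\eta(\tau_s-\tau_{s,i})}\Big)\\
&+\Big(1+\eta A_b(v)-\frac\eta\kappa\,\E\tau_s\Big)\log|\zeta|
\end{align*}
has a positive last coefficient, so it is plurisubharmonic on $\Omega$. It is also $\Gamma$-invariant. Let $\Xi$ be the set of points near which $e^{-2\varphi}$ is not integrable. We claim that $\Xi$ is a finite nonempty subset of $\T\times\{0\}$.

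Take $(Y,E)$ as in Step A. Since $\mu:Y\to\T$ is proper, integrability can be tested on $Y$. Let $y_1,\ldots,y_k$ be local equations of the components of $E$ through a point $y\in Y$, and substitute $|y_i|=e^{-\xi_i}$ and $|\zeta|=e^{-t}$. Including the Jacobian of $\mu$, the integral near $(y,0)$ is comparable to the integral of $e^{-2L(\xi,t)}$ over a translate of the positive orthant, where
$$L(\xi,t)=A_b(v_\xi)-\eta tA_b(v)+\frac1\kappa\,\E\max_i\big(\eta t\,\tau_{s,i}-v_\xi(f_{s,i})\big).$$
The function $L$ is piecewise linear and homogeneous. Hence the integral converges exactly when $L>0$ on the closed orthant minus the origin. Near a point with $\zeta\neq0$, the same test applies with $t=0$.

Since $1\in V_s$, we have $L(\xi,0)=A_b(v_\xi)>0$ for $\xi\neq0$. For $t>0$, we have $L(\xi,t)=\eta tD(v_{\xi/(\eta t)})\geq0$. A zero of $L$ therefore gives a minimizer attached to a stratum through $y$, and by assumption $\mu$ maps this stratum to a point. There are finitely many strata, so $\Xi$ is finite. Theorem \ref{thm-JM}.2 applied to $v$ gives a zero of $D$ attached to a stratum, so $\Xi$ is nonempty. This proves the claim.

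Fix $(x,0)\in\Xi$. Choose a smooth compactly supported $\chi$ on $\Omega$ that equals $1$ near $(x,0)$ and $0$ near the other points of $\Xi$. For a small $\delta>0$, \eqref{eq-budget} gives
$$\psi:=2\varphi+\delta\sum_j\log(1+|z_j|^2)+|\zeta|^2\leq3\sum_j\log(1+|z_j|^2)+O(1).$$
Let $h$ be given by Theorem \ref{thm-L2}. It is holomorphic near $\Xi$, so it must vanish on $\Xi$. Thus $P=\chi-h$ is holomorphic on $\Omega$, agrees with $\chi$ on $\Xi$, and satisfies
$$\int_\Omega|P|^2\prod_j(1+|z_j|^2)^{-3}<\infty.$$
By Parseval's identity, each monomial in the Laurent expansion of $P$ has a finite integral of this kind. For an integer $a$, the integral $\int_{\C^\times}|z|^{2a}(1+|z|^2)^{-3}$ is finite only when $a\in\{0,1\}$. Hence $P(z,0)=\sum_{a\in\{0,1\}^N}p_az^a$.

As $\Xi$ is $\Gamma$-invariant, the function $\gamma\mapsto P(\gamma x,0)$ on $\Gamma$ is the indicator of the identity. All its Fourier coefficients are nonzero, so every element of $G$ equals $\pi(a)$ for some $a\in\{0,1\}^N$. This contradicts $\Sigma(S)\neq G$.

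\subsection*{Step C} The matroid.

By Step B and Theorem \ref{thm-JM}.2, there is a minimizer $v=v_\xi$ whose center $Z$ has positive dimension, and which is monomial with positive weights $\xi_1,\ldots,\xi_k$ along a stratum $C$ of a log resolution $(Y,E)$. We allow $k=0$ and $C=Y$.

Let $J$ be the set of $j$ for which $z_j$ is nonconstant on $Z$. Let $\M$ be the matroid of algebraic independence of the functions $z_j|_Z$, for $j\in J$. Then $J$ is nonempty and $\M$ is loopless. Choose a general point $y\in C$. It lies on no further component of $E$, and for each base $I$ the differentials of the $z_j|_C$ with $j\in I$ are independent at $y$.

We may assume $\mu(y)=(1,\ldots,1)$. To see this, translate $v$ by the inverse of $x=\mu(y)$. This changes neither $A$ nor $\Theta$, and it replaces $v(z_j^{n_j}-1)$ by $v(z_j^{n_j}-x_j^{n_j})$. These two numbers agree if $x_j^{n_j}=1$, and otherwise the first is zero. So the translate is again a minimizer. In particular, we now have $z_j=1$ on $C$ for $j\notin J$.

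Fix $\lambda\in\R_{>0}^J$ and $I\in\B_\lambda$, and put $t_j=z_j-1$. Complete the equations $y_1,\ldots,y_k$ of $C$ and the $t_j$ with $j\in I$ to regular parameters at $y$, using further functions $u_l$. Expand $f\in R$ in the monomials $y^\alpha t^\gamma u^\delta$. Order these first by $\xi\cdot\alpha$, then by $\lambda\cdot\gamma$, then by total degree, and finally lexicographically. This is a well-ordering compatible with multiplication. Let $\nu(f)=(\alpha,\gamma,\delta)$ be the least exponent occurring in $f$, and put $o(f)=\lambda\cdot\gamma$. Then $v(f)=\xi\cdot\alpha$ and $\nu(fg)=\nu(f)+\nu(g)$.

The number $o(f)$ does not depend on $I$. Indeed, since $I\in\B_\lambda$, each $j\in J$ lies in the span of $\{i\in I:\;\lambda_i\geq\lambda_j\}$. By the constant rank theorem, $t_j|_C$ is a power series without constant term in the corresponding $t_i|_C$. Hence
\begin{equation}\label{eq-order}
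o(t_j)\geq\lambda_j\quad\mbox{ for all $j\in J$}.
\end{equation}
The initial form of $f$ with respect to $v$ is a polynomial in $y_1,\ldots,y_k$ whose coefficients are germs on $C$. By \eqref{eq-order}, $o(f)$ is the largest $a$ such that all these coefficients lie in the ideal generated by the monomials of $\lambda$-weight at least $a$ in the $t_j|_C$, $j\in J$. This description does not involve $I$.

Choose bases $(f_{s,i})_i$ of the $V_s$ on which $\nu$ is injective. They are adapted to $v$, and also to the lexicographically ordered pair $(v,o)$. Consequently the mean order
$$\bar o_s=\Theta(X_s,v)^{-1}\sum_ie^{-v(f_{s,i})}\,o(f_{s,i})$$
is independent of these bases and of $I$.

\subsection*{Step D} An upper bound for the mean order.

Let $v_\varepsilon$ be the monomial valuation at $y$ with weight $\xi_i$ on $y_i$, weight $\varepsilon\lambda_j$ on $t_j$ for $j\in I$, and weight $0$ on each $u_l$. For any fixed nonzero $f\in R$ and all small $\varepsilon>0$, we have $v_\varepsilon(f)=v(f)+\varepsilon\,o(f)$. By Theorem \ref{thm-JM}.1, $A(v_\varepsilon)=A(v)+\varepsilon\lambda(I)$. Since $t_j$ divides $z_j^{n_j}-1$, it follows from \eqref{eq-order} that
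$$0\leq F_f(v_\varepsilon)-F(v)\leq\varepsilon\Big(\kappa\lambda(I)-\kappa\sum_{j\in J}\lambda_jb_j-\E\bar o_s\Big)+O(\varepsilon^2).$$
Therefore
\begin{equation}\label{eq-upper}
\frac1\kappa\,\E\bar o_s\leq\lambda(I)-\sum_{j\in J}\lambda_jb_j.
\end{equation}

\subsection*{Step E} A lower bound for the mean order.

Fix a value of $s$ and any $I\in\B_\lambda$. Let $\sigma_j$, $\theta_j$ and $U\subseteq\Z^I\subseteq\Z^N$ be as in Lemma \ref{lem-orthant}, and put $\sigma_j=0$ for $j\notin I$. Fix a transversal of $K$ in $G$. For each $a\in U$, choose $e(a)\in\{0,\ldots,m-1\}^N$, supported outside $J$, such that $\pi(a+e(a))$ lies in the transversal. The set
$$X'=X_s+\{a+e(a):\;a\in U\}$$
meets at most $|G/K|$ cosets of $\Lambda$. So Lemma \ref{lem-box} gives
\begin{equation}\label{eq-growth}
\frac{\Theta(X',v)}{\Theta(X_s,v)}\leq|G/K|\prod_{j=1}^N\Big(1+\frac{\sigma_j+3m}{\kappa s_j}\Big).
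\end{equation}

For $\gamma\in U$, expand $t^\gamma$ in the monomials $z^a$ with $a\in U$, and replace each $z^a$ by $z^{a+e(a)}$. The resulting polynomial $q_\gamma$ agrees with $t^\gamma$ on $C$, so $\nu(q_\gamma)=(0,\gamma,0)$. Since $q_\gamma V_s\subseteq V_{X'}$, the set $\nu(V_{X'})$ contains $\nu(V_s)+(0,U,0)$. Moreover, $\Theta(X',v)$ is the sum of $e^{-\xi\cdot\alpha}$ over $(\alpha,\gamma,\delta)\in\nu(V_{X'})$.

Now use Jensen's inequality, and then apply Lemma \ref{lem-orthant} to each slice of $\nu(V_s)$ with fixed $(\alpha,\delta)$. This yields
$$e^{-\bar o_s/\kappa}\leq\frac1{\Theta(X_s,v)}\sum_{(\alpha,\gamma,\delta)\in\nu(V_s)}e^{-\xi\cdot\alpha-\lambda\cdot\gamma/\kappa}\leq\frac{\Theta(X',v)}{\Theta(X_s,v)}\prod_{j\in I}\theta_je^{-\lambda_js_j}.$$
As $\kappa\to\infty$, we have $\theta_j\to1$ and $1+\sigma_j/(\kappa s_j)\to(e^{\lambda_js_j}-1)/(\lambda_js_j)$ for $j\in I$. Combining the last display with \eqref{eq-growth}, we obtain
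\begin{equation}\label{eq-lower}
\frac{\bar o_s}\kappa\geq\sum_{j\in I}\Psi(\lambda_js_j)-\log|G/K|-\varepsilon_\kappa.
\end{equation}
Here $\varepsilon_\kappa\to0$, and $\varepsilon_\kappa$ depends only on $\kappa$, $N$, $m$, $\lambda$ and the distribution of $s$.

There are finitely many matroids on subsets of $\{1,\ldots,N\}$, so some $\M$ occurs for arbitrarily large $\kappa$. For this $\M$ and any $\lambda$, maximize \eqref{eq-lower} over $I$, take expectations, compare with \eqref{eq-upper}, and let $\kappa\to\infty$. This gives \eqref{eq-main}.
\end{proof}

It remains to choose $b$ and $s$. Let $c_0=e^{-156}$, and define $\w_0$ in the same way as $\w$, with $c_0$ in place of $c$.

\begin{corollary}\label{cor-weight}
Let $S=g_1\bdot\ldots\bdot g_N$ have nonzero terms and satisfy $\la S\ra=G\neq\Sigma(S)$. Then there is a nonempty $J\subseteq\{1,\ldots,N\}$ such that
$$\sum_{j\in J}\w_0(\ord(g_j))<\log|G/K|,\quad\mbox{ where }K=\la g_j:\;j\notin J\ra.$$
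\end{corollary}

\begin{proof}
We choose the $s_j$ independently. Write $n=n_j$ and $L=\log n$. If $L<150$, let $b_j=1/(20n)$ and $s_j=2.9$. If $L\geq150$, let
$$b_j=\frac{1-4/L}{n}\qquad\mbox{and}\qquad s_j=2+\frac1L+\frac{n}{L\max\{1,nU_j\}^2},$$
where $U_j$ is uniform on the real interval $[0,1]$. In the second case $\E s_j<2+3/L$, so \eqref{eq-budget} holds in both. Let $\M$ and $J$ be given by Proposition \ref{prop-matroid}.

We use the principal partition of $\M$. Let $J_1$ be a maximal nonempty set maximizing $b(F)/\rk(F)$. It is a flat. Contract it and repeat. This partitions $J$ into sets $J_1,\ldots,J_k$ carrying loopless minors $\M_i$ of ranks $d_i$. The densities $\beta_i=b(J_i)/d_i$ are strictly decreasing, and the vector $x_j=b_j/\beta_i$, $j\in J_i$, satisfies the hypothesis of Lemma \ref{lem-matroid} in $\M_i$, with $x(J_i)=d_i$.

Let $\lambda$ take the value $\lambda^{(i)}$ on $J_i$, where $\lambda^{(1)}>\ldots>\lambda^{(k)}>0$. Then $\B_\lambda$ consists of the unions of bases $I_i$ of the $\M_i$, and \eqref{eq-main} reads
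$$\sum_{i=1}^k\Big(\E\max_{I_i}\sum_{j\in I_i}\Psi(\lambda^{(i)}s_j)-\lambda^{(i)}(1-\beta_i)d_i\Big)\leq\log|G/K|.$$
Letting $\lambda^{(1)}\to\infty$ shows that $\beta_1<1$. We may therefore take $\lambda^{(i)}=\sqrt{\beta_i}/(1-\beta_i)$. Lemma \ref{lem-matroid} now gives
$$\sum_{j\in J}\Delta_j\leq\log|G/K|,\quad\mbox{ where }\ \Delta_j=\frac{b_j}{\beta_i}\Big(\E\Psi(\lambda^{(i)}s_j^*)-\sqrt{\beta_i}\Big)\ \mbox{ for $j\in J_i$},$$
and $\Pb(s_j^*\leq y)=\Pb(s_j\leq y)^{1/x_j}$. It suffices to prove $\Delta_j>\w_0(n_j)$ for each $j$. We drop the indices, and note that $\lambda\geq\sqrt\beta$.

If $L<150$, concavity gives $\Psi(2.9\lambda)\geq\sqrt\beta\,\Psi(2.9)\geq1.06\sqrt\beta$. Hence
$$\Delta\geq0.06\,b=0.003/n>e^{-6}/n>c_0\geq\w_0(n).$$
Now let $L\geq150$. Since $L-9>\log(1+c_0n)$, it is enough to prove $\Delta\geq b(L-5)$.

Suppose $\beta<L^{-5}$. We have $s^*\geq2+1/L$, so the second bound in \eqref{eq-psi} gives
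$$\Psi(\lambda s^*)-\sqrt\beta\geq\frac{\sqrt\beta}{2L}-\frac{3\beta}8\geq\frac{\sqrt\beta}{4L}.$$
Thus $\Delta\geq bL^{3/2}/4\geq bL$.

Suppose $\beta\geq L^{-5}$. The variable $s^*$ is obtained from $s$ by replacing $U$ with a variable $U^*$ such that $\Pb(U^*\geq u)=(1-u)^{1/x}$. Since $\E U^*\leq x\leq1/(n\beta)$, Jensen's inequality gives $\E\log\max\{1,nU^*\}\leq\log(2/\beta)$. By the first bound in \eqref{eq-psi},
$$\E\Psi(\lambda s^*)-\sqrt\beta\geq M:=L-\log\big((1-\beta)L\big)+\tfrac52\log\beta-3.$$
Here $M\geq L-13.5\log L-3\geq L/2$. If $\beta\leq1/2$, then $\Delta\geq2bM\geq bL$. If $\beta>1/2$, put $y=(1-\beta)L$. Then
$$\frac\Delta b\geq\frac M\beta\geq M+(1-\beta)M\geq L-5-\log y+\frac y2\geq L-5,$$
which completes the proof.
\end{proof}

\section{Subsequence Sums}\label{sec-subsums}

Call a nonempty sequence $T$ of nonzero terms \emph{heavy} if $\w_0(T)\geq\log|\la T\ra|$. Call it \emph{minimal heavy} if, in addition, no proper subsequence is heavy.

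\begin{lemma}\label{lem-heavy}
If $T$ is minimal heavy, then $\Sigma(T)=\la T\ra$.
\end{lemma}

\begin{proof}
Otherwise, apply Corollary \ref{cor-weight} in the group $\la T\ra$, and delete the terms indexed by $J$. This leaves a proper subsequence $T'$ with
$$\w_0(T')>\log|\la T\ra|-\log|\la T\ra/\la T'\ra|=\log|\la T'\ra|\geq0.$$
So $T'$ is nonempty and heavy, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Passing to $G/H$ and discarding zero terms, we may assume that $\Sigma(S)$ is aperiodic, that $G$ is nontrivial, and that no term is zero. If $\w(S)\geq\log|G|$, then $S$ is heavy and has a minimal heavy subsequence $T$. By Lemma \ref{lem-heavy}, $\Sigma(S)=\la T\ra+\Sigma(S\bdot T^{[-1]})$. This set is periodic, a contradiction.
\end{proof}

For Theorem \ref{thm-coset} we need some known results. The first is contained in \cite[Theorem 5.7.3]{GHK}. The others are, in order, the Subsum Kneser's Theorem as stated in \cite{Gry}, Lemma 4.1 of \cite{Gry}, and Corollary 3.3.1 of \cite{Gry}.

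\begin{theirtheorem}\label{thm-known}
Let $S\in\Fc(G)$. In Items 2 and 3, assume $1\leq\mathsf h(S)\leq n\leq|S|$, let $H=\mathsf H(\Sigma_n(S))$, let $X\subseteq G/H$ consist of the elements occurring at least $n$ times in $\phi_H(S)$, and let $e$ count the terms of $\phi_H(S)$ outside $X$.
\begin{itemize}
\item[1.] If $|S|\geq|G|$, then $S$ has a nonempty zero-sum subsequence of length at most $\mathsf h(S)$.
\item[2.] $|\Sigma_n(S)|\geq((|X|-1)n+e+1)|H|$.
\item[3.] If $|\Sigma_n(S)|<|S|-n+1$, then $\la\phi_H^{-1}(X)\ra_*$ equals $H$ or $\la\supp(S)\ra_*$.
\item[4.] If $A\subseteq G$ satisfies $\la A\ra_*=G$ and $n|A|>|G|$, where $n\geq\exp(G)$, then $nA=G$.
\end{itemize}
\end{theirtheorem}

\begin{proof}[Proof of Theorem \ref{thm-coset}]
We first show that $\Sigma(S)=G$. Otherwise $H=\mathsf H(\Sigma(S))$ is proper. The number of terms outside $H$ is at most $|G/H|-2$ by Kneser's Theorem, and it is less than $\log|G/H|/\w(\exp(G/H))$ by Theorem \ref{thm-main}. This contradicts the hypothesis. The same argument applies to every translate of $S$. The remaining reductions follow \cite{Gao} and \cite{Gry}.

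1. Translate $S$ so that $0$ has multiplicity $h=\mathsf h(S)$. Given $g\in G$, let $T\mid S$ be a shortest subsequence with $\sigma(T)=\sigma(S)-g$. Then $T$ is zero-sum free. So $S\bdot T^{[-1]}=0^{[h]}\bdot W$, where $\sigma(W)=g$ and $|W|\geq|G|-h$. As long as $|W|>|G|$, use Theorem \ref{thm-known}.1 to remove a nonempty zero-sum subsequence of length at most $h$. We end with $|G|-h\leq|W|\leq|G|$, and adding zeros gives $g\in\Sigma_{|G|}(S)$.

2. Suppose $\Sigma_n(S)\neq G$, and take $H$, $X$ and $e$ as in Theorem \ref{thm-known}. Since $\mathsf h(S)\leq n$, we have $n|X||H|\geq|S|-e$. If $e\geq n-1$, then Theorem \ref{thm-known}.2 gives $|\Sigma_n(S)|\geq|S|-n+1\geq|G|$. So $e\leq n-2$, and hence $n|X|>|G/H|$.

The hypothesis implies $\la\supp(S)\ra_*=G$. If $|X|\geq2$, then Items 3 and 4 of Theorem \ref{thm-known} give $G/H=nX\subseteq\phi_H(\Sigma_n(S))$, a contradiction. So we may translate $S$ to have $X=\{0\}$. Now $\phi_H(S)$ has at least $n$ zero terms and fewer than $n$ nonzero terms. Thus $\phi_H(\Sigma_n(S))=\phi_H(\Sigma(S))=G/H$, again a contradiction.
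\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-davenport}]
We use induction on $|G|$. If $S$ is not heavy, there is nothing to prove. Otherwise let $T\mid S$ be minimal heavy, with terms of orders $n_1\leq\ldots\leq n_k$, and let $K=\la T\ra$. By minimality,
$$\log|K|\leq\w_0(T)\leq\log|K|+\w_0(2).$$
Since $|K|\geq n_k\geq1+c_0n_k$, the first inequality gives $\sum_j1/n_j\geq1$. Also $(1+2c)^2\leq1+2c_0$, so for $n\geq 2$ we have
$$\w_0(n)-\w(n)\geq\frac1n\log\frac{1+2c_0}{1+2c}\geq\frac{\w_0(2)}n.$$
Hence $\w(T)\leq\w_0(T)-\w_0(2)\leq\log|K|$.

By Lemma \ref{lem-heavy}, $\Sigma(T)=K$, so $\phi_K(S\bdot T^{[-1]})$ is zero-sum free. Its terms are nonzero, and passing to the quotient does not increase orders. Induction therefore gives $\w(S\bdot T^{[-1]})\leq\log|G/K|$, and so $\w(S)\leq\log|G|$.

The bound for $\mathsf D(G)$ follows from $\w(S)\geq|S|\,\w(m)$. The last assertion follows from this and the standard bound $\mathsf D(C_m^r)\geq r(m-1)+1$.
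\end{proof}

The construction for Theorem \ref{thm-bases}.2 recombines the $P$- and $Q$-components of different variables, a device also used in \cite{GGWZ}. The chain of three rectangles is modelled on Shearer's extremal examples for the Local Lemma \cite{Shearer}.

\begin{proof}[Proof of Theorem \ref{thm-bases}]
1. Let $S$ be a union of $k\geq\log m/\w(m)$ generating sets, and suppose $H=\mathsf H(\Sigma(S))$ is proper. Each generating set has at least $\log|G/H|/\log m$ elements outside $H$. Hence $\w(\phi_H(S))\geq\log|G/H|$, contrary to Theorem \ref{thm-main}.

2. Identify $C_m$ with $C_P\times C_Q$ by $1\mapsto(1,1)$. Let $A\subseteq C_P$ and $B\subseteq C_Q$ be intervals with $|A|=\lceil2P/3\rceil$ and $|B|=\lceil2Q/3\rceil$, and put
$$R_1=C_P\times(C_Q\setminus B),\qquad R_2=A\times B,\qquad R_3=(C_P\setminus A)\times C_Q.$$
The sets $R_1$ and $R_3$ are disjoint unions of $P$ and of $Q$ intervals of $C_m$, respectively. Cutting $R_2$ along its diagonals divides it into $|A|+|B|-1\leq4Q/3$ intervals. Index the intervals of $R_h$ by a set $D_h$, and let $D$ be the disjoint union of $D_1$, $D_2$ and $D_3$. Write the $i$-th interval as $I_i=p_i+\{1,\ldots,t_i\}$.

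Let $G=C_m^D$, with standard basis $(e_i)_{i\in D}$. Define a homomorphism $\Phi:C_P\times C_Q\times C_P\times C_Q\to G$ by
$$\Phi(x_0,x_1,x_2,x_3)_i=\begin{cases}(x_0,x_1)&\mbox{if }i\in D_1,\\(x_2,x_1)&\mbox{if }i\in D_2,\\(x_2,x_3)&\mbox{if }i\in D_3.\end{cases}$$
Every $x$ has $x_1\notin B$, or $(x_2,x_1)\in A\times B$, or $x_2\notin A$. Hence
\begin{equation}\label{eq-cover}
\mbox{for every $x$ there is an $i\in D$ with }\Phi(x)_i\in I_i.
\end{equation}

Put $\rho_h=\sum_{i\in D_h}(t_i+u)$. We have $|R_1|,|R_3|\leq m/3$ and $|R_2|\leq4(P+1)(Q+1)/9\leq(4m+8Q)/9$. Since $21u+8\leq2P$, it follows that
$$\max\{\rho_1,\rho_3\}+\rho_2\leq\frac{7m+(21u+8)Q}9\leq m\leq m-1+u.$$
Start with $m-1+u$ copies of the standard basis. In each of $\rho_2$ copies, replace one $e_i$ with $i\in D_2$ by $\Phi(1,1,1,1)$. In each remaining copy, replace at most one $e_i$ with $i\in D_1$ by $\Phi(1,1,0,0)$, and at most one $e_i$ with $i\in D_3$ by $\Phi(0,0,1,1)$. By the last display, we can arrange that every $e_i$ is replaced exactly $t_i+u$ times.

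Every copy is still a basis. Indeed, all coordinates of $\Phi(1,1,1,1)$ equal $1$, the vector $\Phi(1,1,0,0)$ is $1$ on $D_1$ and $0$ on $D_3$, and the vector $\Phi(0,0,1,1)$ is $0$ on $D_1$ and $1$ on $D_3$.

The union of these bases consists of $m-1-t_i$ copies of each $e_i$, together with terms from the image of $\Phi$. If $(p_i)_{i\in D}$ were a subsum, there would be an $x$ and integers $0\leq a_i\leq m-1-t_i$ with $\Phi(x)_i=p_i-a_i$ for all $i$. But then $\Phi(x)_i\notin I_i$ for all $i$, contradicting \eqref{eq-cover}.
\end{proof}

\end{document}
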